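\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\R}{\mathcal R}

\begin{document}

\title{Discrete fronts and pulses of arbitrary amplitude: existence, uniqueness and stability in the FPU chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study supersonic fronts (superkinks) and pulses (solitary waves) in the Fermi-Pasta-Ulam chain. For hardening-softening springs, computations by Vainchtein and Truskinovsky indicated that these waves form one family and are stable. We prove that this family exists in the lattice. There is exactly one symmetric single-hump pulse for each speed between the sound speed and the superkink speed, there is none for other speeds, and the pulse splits into a kink and an antikink in the superkink limit. We then prove, for any smooth springs with positive stiffness, that every monotone superkink is nonlinearly asymptotically stable. A symmetric single-hump pulse is asymptotically stable if the derivative of its energy with respect to speed is positive, and linearly unstable if it is negative. The derivative is positive on both sides of the superkink limit. The stability proofs use neither integrability nor a small parameter. They rest on a star-triangle argument showing that the relevant Floquet multipliers are real.
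\end{abstract}

\section{Introduction}

A chain of masses and nonlinear springs can carry a localized signal without radiating energy. The signal may be a solitary wave, which returns the chain to its original state, or a superkink, which leaves it in a different one. In a non-integrable Fermi-Pasta-Ulam (FPU) chain both are governed by advance-delay equations. Their stability is hard to decide, because the lattice lacks the continuous translation symmetry on which the usual energy-momentum method depends.

Vainchtein and Truskinovsky \cite{VT} considered springs that harden up to a critical strain and soften beyond it. They found that solitary waves fill two ranges of speed that meet at the speed of a superkink, where the waves broaden into kink-antikink pairs. All these waves appeared stable, apart from weak oscillatory instabilities attributed to the finite length of the computed chain. The structure of the family was derived for a quasicontinuum model, studied further in \cite{HV}. For the lattice, both the structure and the stability were numerical findings.

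Existence of superkinks was proved in \cite{Iooss,HR}, and existence of solitary waves in \cite{FW,Her}, where the speed arises as a Lagrange multiplier. The connection between the two has been worked out for piecewise linear springs \cite{GT,VT2}. Related bump solutions occur in nonlocal bistable equations \cite{CR,DOP}.

Less is known about stability. For solitary waves it has been proved near the sound speed \cite{FP}, for the Toda lattice \cite{MP}, and in the high-energy limit of singular potentials \cite{HM}. The last paper points out that moderate speeds remain open, and the recent two-dimensional result \cite{Yam} is again near-sonic. The energy criterion of \cite{Xu} identifies the speeds at which Floquet multipliers pass through $1$, but it does not exclude complex unstable multipliers. For superkinks, the closest result we know is the long but finite time approximation of small waves in \cite{NW}.

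Here we treat these questions at arbitrary amplitude. We construct the family of \cite{VT} in the lattice and prove that its members are unique. We prove that all monotone superkinks are asymptotically stable, and that the energy criterion decides the stability of symmetric single-hump pulses. The last two results require only that the springs have positive stiffness.

The main new step is Proposition~\ref{prop:real}, which rules out complex multipliers. Its proof combines the star-triangle relation, in the form of Lam and Pylyavskyy \cite{LP} but with the opposite sign, with a rearrangement modeled on the LR algorithm \cite{Rut}. Pulses are reduced to this proposition by a Moutard transformation \cite{NS}, which plays the role that the B\"acklund transformation has in \cite{MP}. The use of total positivity to count eigenvalues follows \cite{Karlin,Albert}, and the strategy of proving uniqueness by continuation to an integrable case follows \cite{FL}.

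Section~\ref{sec:set} formulates the problem and the results. Section~\ref{sec:K} collects properties of the linearized problem, and Section~\ref{sec:family} constructs the family. The Floquet multipliers are located in Section~\ref{sec:floquet}, and stability is proved in Section~\ref{sec:stab}. Section~\ref{sec:concl} discusses what remains open.

\section{Superkinks and solitary waves: setting and results}
\label{sec:set}

The strains and particle velocities satisfy
\[
\dot w_n=v_n-v_{n-1},\qquad \dot v_n=f(w_{n+1})-f(w_n).
\]
Throughout, $f\in C^3(I)$ and $f'>0$ on an open interval $I$ containing all strains considered. We call $f$ \emph{hardening-softening} if $f''>0$ to the left and $f''<0$ to the right of some $w_*\in I$.

Let $(w_B,v_B)$ be the state ahead of a wave with speed $V>0$. Choose a sign and put
\[
F(W)=\pm\bigl(f(w_B\pm W)-f(w_B)\bigr),\qquad q_{-2n}=\pm(w_n-w_B),\qquad q_{-2n-1}=\mp(v_n-v_B).
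\]
The two signs cover kinks and antikinks, and tensile and compressive pulses. The equations become
\begin{equation}\label{eq:fpu}
\dot q=D\mathcal F(q),\qquad (Dz)_j=z_{j+1}-z_{j-1},
\end{equation}
where $\mathcal F(q)_j=F(q_j)$ for even $j$ and $\mathcal F(q)_j=q_j$ for odd $j$.

A traveling wave has the form $q_j=Q_j(s)$ with $s=j+2Vt$. Subscripts of profile functions are always read modulo $2$. Note that $s$ increases toward the \emph{rear} of the wave. With $W=Q_0$ and $Bu(s)=\int_{s-1}^{s+1}u$, integration of \eqref{eq:fpu} gives
\begin{equation}\label{eq:tw}
V^2W=\Lambda F(W),\qquad 2VQ_1=BF(W),\qquad \Lambda=\tfrac14B^2 .
\end{equation}
Here $\Lambda$ is convolution with an even probability density $\Lambda(s)$ supported in $[-2,2]$.

A \emph{superkink} is a nondecreasing solution with $W(-\infty)=0$, $W(\infty)=d>0$ and $V^2>F'(0),F'(d)$. A \emph{pulse} is a positive even solution that decreases to zero on $s>0$. It is \emph{supersonic} if $V>c:=\sqrt{F'(0)}$. Its energy relative to the background is
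\[
H=\sum_{j\ \rm even}\Phi(q_j)+\sum_{j\ \rm odd}\tfrac12q_j^2,\qquad \Phi(W)=\int_0^WF .
\]

\noindent{\bf The family.} For hardening-softening $f$ and $w_B\ne w_*$, we choose the sign so that $F''(0)>0$. Define
\[
\Psi(W)=\int_0^WrF'(r)\,dr,\qquad \A(W)=\Psi(W)-\tfrac12WF(W).
\]
The jump conditions for a superkink \cite{HR,VT} are $\A(d)=0$ and $V^2=V_{SK}^2:=F(d)/d$. Suppose that they hold for $w_B=w_+$ and some $d>0$, with $w_-=w_+\pm d\in I$. Put $c_+=c$ and $c_-^2=\max_{W>0}F(W)/W$. For $V_{SK}<V<c_-$, let $w_S(V)=w_+\pm W_1$, where $W_1$ is the largest root of $F(W)=V^2W$.

\begin{theorem}\label{th:family}
In this setting the following hold.
\begin{enumerate}
\item[(a)] A pulse with background $w_+$ exists if and only if $c_+<V<V_{SK}$. It is unique, and $W(0)<d$.
\item[(b)] For $V_{SK}<V<c_-$ there is exactly one pulse with background $w_S(V)$.
\item[(c)] Both branches are $C^1$ in $V$. As $V\to V_{SK}$ along either of them, there are $L(V)\to\infty$ such that
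\begin{equation}\label{eq:split}
\sup_s|W(s)-W_{SK}(L-|s|)|\to0 .
\end{equation}
Here $W_{SK}$ is the superkink with background $w_+$ in case (a) and $w_-$ in case (b). It is unique up to translation.
\end{enumerate}
\end{theorem}

\noindent{\bf Stability.} As in \cite{FP}, decay is measured in a norm that discounts radiation left behind the wave. Let $X_\eta$ be the space with norm $\|y\|_\eta^2=\sum_je^{-2\eta j}|y_j|^2$. At each end of the wave, the equation $\sinh\kappa/\kappa=V/\sqrt{F'(W(\pm\infty))}$ has one positive root. Let $\kappa$ be the smaller of the two.

We call a wave $q^*$ \emph{asymptotically stable} if for each $0<\eta<\kappa/2$ there are $\delta_0,C,\gamma>0$ with the following property. If
\[
\delta:=\|q(0)-q^*(0)\|_{\ell^2}+\|q(0)-q^*(0)\|_\eta\le\delta_0,
\]
then there is a wave $q^\infty$ of the same type and background, whose phase and speed $V_\infty$ are within $C\delta$ of those of $q^*$, such that for all $t\ge0$
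\[
\|q(t)-q^\infty(t)\|_{\ell^2}\le C\delta,\qquad
e^{-2\eta V_\infty t}\|q(t)-q^\infty(t)\|_\eta\le C\delta e^{-\gamma t}.
\]
For a superkink, $q^\infty$ is a translate of $q^*$.

\begin{theorem}\label{th:kink}
For any $f\in C^3(I)$ with $f'>0$, every superkink is asymptotically stable.
\end{theorem}

For the cubic force of \cite{VT}, this covers the entire range of superkink speeds considered there.

\begin{theorem}\label{th:pulse}
For any $f\in C^3(I)$ with $f'>0$, every supersonic pulse lies on a locally unique $C^1$ curve of pulses with the same background, parameterized by $V$. Let $H'$ be the derivative of the energy along this curve.
\begin{enumerate}
\item[(a)] If $H'>0$, the pulse is asymptotically stable.
\item[(b)] If $H'<0$, it has a real Floquet multiplier greater than one.
\item[(c)] On both branches of Theorem~\ref{th:family}, $H'>0$ for all $V$ sufficiently close to $V_{SK}$.
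\end{enumerate}
\end{theorem}

\section{The linearized problem}
\label{sec:K}

Linearize \eqref{eq:fpu} about a wave, put $\tau=2Vt$, and write the perturbation as $Dz$. Nothing is lost, since $D$ is an isomorphism of $X_\eta$ for $\eta>0$. The result is
\begin{equation}\label{eq:lin}
\frac{dz_j}{d\tau}=b_j(j+\tau)\,(Dz)_j,
\end{equation}
with $b_0=F'(W)/2V$ and $b_1=1/2V$. Let $(Tz)_j=z_{j-1}$. The Floquet multipliers are the eigenvalues of the monodromy operator $\M:z(0)\mapsto T^2z(2)$ on $X_\eta$.

We will need \eqref{eq:lin} for general positive continuous $b_0,b_1$ that have positive limits at $\pm\infty$ and satisfy
\[
\bar b:=\max_\pm\sqrt{b_0b_1}(\pm\infty)<\tfrac12 .
\]
Then $\kappa$ is defined by $2\bar b\sinh\kappa=\kappa$. A solution of the form $z_j=Y_j(j+\tau)$ is called \emph{stationary}. It satisfies $Y_j'=b_jBY_{j+1}'$, so that
\begin{equation}\label{eq:K}
u=Y_0'/\sqrt{b_0}\quad\text{solves}\quad u=Ku,\qquad K=\sqrt{b_0}\,B\,b_1B\sqrt{b_0}.
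\end{equation}
For a traveling wave, $Z_0=F(W)$, $Z_1=Q_1$ is a stationary solution. It represents translation, since $DZ=2VQ'$.

On $L^2(\mathbb R)$ we have $K=\Gamma^*\Gamma$ with $\Gamma=\sqrt{b_1}B\sqrt{b_0}$. Up to a compact operator, $\Gamma$ is the direct sum of its limiting convolutions on two half-lines. Hence the essential spectrum of $K$ lies in $[0,4\bar b^2]\subset[0,1)$.

We use three standard facts. Let $G$ be a bounded self-adjoint integral operator on a connected open set, whose kernel is continuous, nonnegative, and positive on the diagonal.
\begin{enumerate}
\item[(P1)] If $Gu\le u$ for some positive function $u$, then $\|G\|\le1$ (Schur's test).
\item[(P2)] If $\|G\|$ is an eigenvalue, it is simple and has a strictly positive eigenfunction \cite[Sec.~XIII.12]{RS}.
\item[(P3)] If $\|G\|\le1$, and $v\in L^2$ satisfies $0\le v\le Gv$ and vanishes on an open set, then $v=0$. This follows from (P2).
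\end{enumerate}
Also, a nonzero nonnegative solution of $u=Gu$ is strictly positive.

\begin{lemma}\label{lem:tail}
Fix one end of the real line. Let $m(\nu)=4b_0b_1(\sinh\nu/\nu)^2$, with $b_0b_1$ evaluated at that end, and let $m(\kappa_e)=1$, $\kappa_e>0$. Suppose that $Ku=\lambda u$ with $\lambda\ge1$, and that $u=O(e^{\eta_0|s|})$ at that end for some $\eta_0<\kappa_e$.
\begin{enumerate}
\item[(a)] Then $u=O(e^{-\eta|s|})$ whenever $m(\eta)<\lambda$.
\item[(b)] If $\lambda=1$ and $b_0,b_1$ converge exponentially, then $u=Ce^{-\kappa_e|s|}+O(e^{-(\kappa_e+\delta)|s|})$ for some $\delta>0$. If $u>0$ near that end, then $C>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the end $+\infty$, where $Ke^{\pm\eta s}=(m(\eta)+o(1))e^{\pm\eta s}$. For $\max(\eta_0,0)<\eta_1<\kappa_e$, the function $\psi=Ce^{-\eta s}+\epsilon e^{\eta_1s}$ satisfies $K\psi<\lambda\psi$ for $s\ge s_0$, with $s_0$ independent of $C,\epsilon>0$. Choose $C$ so that $|u|\le Ce^{-\eta s}$ on $[s_0-2,s_0]$. The ratio $|u|/\psi$ tends to zero and cannot have a maximum greater than one. Letting $\epsilon\to0$ proves (a).

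For (b), cut $u$ off to a half-line and call the result $v$. Let $K_\infty$ be the limiting convolution, with symbol $m$. By (a), $g=(1-K_\infty)v=O(e^{-(\kappa_e+2\delta)s})$ for small $\delta$. The Laplace transform of $v-g$ is that of $g$ times $m/(1-m)$. We have $|m(\nu)|<m(\operatorname{Re}\nu)$ for nonreal $\nu$, and $m=O(|\nu|^{-2})$ in vertical strips. So shifting the inversion contour crosses only one simple pole, which gives the expansion.

Finally, for small $\delta$ and $s\ge s_0$, the function $\psi=e^{-\kappa_es}+e^{-(\kappa_e+\delta)s}$ satisfies $K\psi\ge\psi$, and $K1<1$. If $\epsilon\psi\le u$ on $[s_0-2,s_0]$, then $\epsilon\psi-u$ cannot have a positive maximum on $s\ge s_0$. Thus $C\ge\epsilon$.
\end{proof}

In particular, for $0<\eta<\kappa$, formula \eqref{eq:K} gives an injection
\begin{equation}\label{eq:inj}
\ker(\M-1)\hookrightarrow\ker_{L^2}(K-1).
\end{equation}
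Indeed, a fixed vector of $\M$ generates a stationary solution with $Y=O(e^{\eta s})$. Lemma~\ref{lem:tail} gives $u\in L^2$, and $u$ determines $Y$ because $Y(-\infty)=0$.

Let $\lambda_1\ge\lambda_2$ be the two largest min-max values of $K$. When $b_0,b_1$ are even, let $K^e$ and $K^o$ be the even and odd parts of $K$. They act on $L^2(0,\infty)$ with kernels $K(x,y)\pm K(x,-y)$.

\begin{lemma}\label{lem:tp}
Let $b_0,b_1$ be even, and suppose that $u=Ku$ has a nonzero odd solution of one sign on $s>0$. Then $\|K^o\|\le1$ and $\lambda_2\le1$. If $\lambda_2=1$, this eigenvalue is simple and its eigenfunction is odd.
\end{lemma}

\begin{proof}
The indicator of $|x-y|<1$ has nonnegative ordered $2\times2$ minors. By the Cauchy-Binet formula, so does $K(x,y)$. The principal minors are positive by the Cauchy-Schwarz inequality. Taking rows $\pm x$ and columns $\pm y$ shows that (P1)--(P3) apply to $K^o$. Hence $\|K^o\|\le1$.

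The minors form the kernel of $K\wedge K$, the restriction of $K\otimes K$ to antisymmetric functions, viewed on $\{x<y\}$. Its norm is $\lambda_1\lambda_2$. Suppose that $\lambda_2\ge1$. Then $\lambda_1,\lambda_2$ have eigenfunctions $\phi_1,\phi_2$, with $\phi_1$ even. By (P2) for $K\wedge K$, the eigenvalue $\lambda_2$ is simple and $\phi_1(x)\phi_2(y)-\phi_2(x)\phi_1(y)$ has one sign on $\{x<y\}$. If $\phi_2$ were even, the map $(x,y)\mapsto(-y,-x)$ would reverse this sign. Thus $\phi_2$ is odd and $\lambda_2=1$.
\end{proof}

\section{The family of traveling waves}
\label{sec:family}

\noindent{\bf Local continuation.} This step does not use the hardening-softening assumption. For a supersonic pulse, $\sqrt{F'(W)}\,W'$ is an odd eigenfunction of $K$ with eigenvalue $1$. By Lemma~\ref{lem:tp}, $\lambda_1>\lambda_2=1$, and $K-1$ has no even kernel.

Consider even continuous functions that vanish at infinity, or that are $O(e^{-\eta|s|})$ with $\eta<\kappa$. On either space, $V^2-\Lambda F'(W)$ is a compact perturbation of the invertible operator $V^2-c^2\Lambda$. It is injective by Lemma~\ref{lem:tail} and the preceding remark, and is therefore invertible. The implicit function theorem gives a locally unique even solution of \eqref{eq:tw} that is $C^1$ in $(F,V)$. By \eqref{eq:tw}, the same dependence holds for $W'$ and $W''$.

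The perturbed solution is again a pulse. The top eigenvalue of $K^o$ is simple and isolated, and $1$ remains an eigenvalue, so it remains the top one. By (P2), $W'$ keeps one sign on $s>0$. This proves the first assertion of Theorem~\ref{th:pulse}.

\medskip
\noindent{\bf Bounds on amplitude and speed.} Now let $F$ be as in Theorem~\ref{th:family}, and put $\R=F^2/2\Psi$. Differentiation gives
\[
\A''=\tfrac12WF'',\qquad (F/W)'=2\A'/W^2,\qquad \R'=FF'\A/\Psi^2 .
\]
Since $\A(0)=\A'(0)=0$, the function $\A$ is positive on $(0,d)$ and negative beyond $d$, and $\A'(d)<0$. The last inequality says that $F'(d)<V_{SK}^2$. The function $\R$ increases from $c^2$ to its maximum $\R(d)=V_{SK}^2$, while $F/W$ first increases and then decreases. For $c<V\le V_{SK}$, the equation $F(W)=V^2W$ therefore has exactly one root $W_C$ in $(0,d)$, and $F'(W_C)>V^2$.

Let $W$ be a pulse and $S=F(W)$. For $h>0$, integration by parts gives
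\[
-\int_0^\infty S'(s)\,[S(s+h)+S(s-h)]\,ds=S(0)S(h)-\int_0^hS(h-s)S'(s)\,ds .
\]
The right side lies strictly between $S(0)S(h)$ and $S(0)^2$. Multiply by $\Lambda(h)$, integrate over $h>0$ and use \eqref{eq:tw}. This yields
\[
\tfrac12V^2W(0)S(0)<V^2\Psi(W(0))<\tfrac12S(0)^2 ,
\]
that is,
\begin{equation}\label{eq:apriori}
W(0)<d,\qquad V^2<\R(W(0))<V_{SK}^2 .
\end{equation}

For $V\le c$, the only solution of \eqref{eq:tw} with values in $[0,d]$ is zero. In this case $F(W)>V^2W$ on $(0,d]$, so $\Lambda W\le W$. But $\Lambda W-W=(\Theta*W)''$, where $\Theta(s)=\int_{|s|}^\infty(r-|s|)\Lambda(r)\,dr$. A bounded concave function is constant, so $\Lambda W=W$. Then $\Lambda(F(W)-V^2W)=0$ and $W=0$. This proves the nonexistence assertions.

\medskip
\noindent{\bf Superkinks.} Uniqueness follows by the usual sliding argument. Let $U_1,U_2$ be superkinks and $u_h=U_1(\cdot+h)-U_2$. Then $V^2u_h=\Lambda(a_hu_h)$, where $a_h>0$ is a difference quotient of $F$. For $h$ bounded below, there are $R$ and $\theta<1$ such that $a_h\le\theta V^2$ wherever $|s|\ge R$ and $u_h<0$. Hence $u_h\ge0$ on $[-R,R]$ implies $\sup(u_h)_-\le\theta\sup(u_h)_-$, and so $u_h\ge0$ everywhere. This applies for large $h$. At the least $h$ with $u_h\ge0$, the function $u_h$ must have a zero, since otherwise $h$ could be decreased. It then vanishes identically.

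\medskip
\noindent{\bf Solitary waves.} The global picture follows from a compactness statement.

\begin{lemma}\label{lem:comp}
Let $F_k$ and $F$ be as in Theorem~\ref{th:family}, with $F_k\to F$ in $C^2$ near $[0,d]$. Let $W_k$ be pulses for $(F_k,V_k)$, and let $V_k\to V$. If $V=c$, then $W_k\to0$ uniformly. If $c<V<V_{SK}$, a subsequence converges uniformly to a pulse. If $V=V_{SK}$, then \eqref{eq:split} holds with $L_k\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{eq:tw} and \eqref{eq:apriori}, the $W_k$ are bounded in $C^2$. Any sequence of translates has a subsequence converging locally uniformly to a solution with values in $[0,d]$. For $V=c$ this solution is zero.

Let $V>c$. The limits at infinity of such a solution are roots of $F(W)=V^2W$. None of them is $W_C$. Otherwise $F_k'(W_k)/V_k^2$ would exceed a fixed constant greater than one on arbitrarily long intervals. A slowly varying test function would then give $\|K^o\|>1$, contrary to Lemma~\ref{lem:tp}.

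If $V<V_{SK}$, the limit of $W_k$ is nonzero by \eqref{eq:apriori} and tends to zero at infinity. It is a pulse, and monotonicity makes the convergence uniform.

If $V=V_{SK}$, then $W_k(0)\to d$ by \eqref{eq:apriori}. A solution with values in $[0,d]$ that attains $d$ is constant. So the points $L_k>0$ with $W_k(L_k)=W_C$ tend to infinity. Every limit of $W_k(L_k-\cdot)$ is nondecreasing and equals $W_C$ at zero, and hence connects $0$ to $d$. Uniqueness of the superkink and monotonicity give \eqref{eq:split}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:family}]
Let $F_T(W)=(c^2/\sigma)(e^{\sigma W}-1)$, with $\sigma=F''(0)/c^2$, be the Toda force that agrees with $F$ to second order at zero. Let $\chi$ be a smooth cutoff equal to one near zero, and put
\[
F_t=F+t\chi(W/\epsilon)(F_T-F),\qquad 0\le t\le1 .
\]
These forces are $O(\epsilon)$-close to $F$ in $C^2$, and satisfy the same assumptions for small $\epsilon$. By local continuation and Lemma~\ref{lem:comp}, the number of pulses is finite and locally constant on the connected set $\{(t,V):c<V<V_{SK}(F_t)\}$. We count them for $t=1$ and $V$ near $c$. There all pulses are small, so they are exponentially localized waves of the Toda lattice. The Toda soliton is one of them.

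There is no other. Normalize $c=1$. An exponentially localized Toda solution is determined by its reflection coefficient on $|z|=1$, together with finitely many bound states $z\in(-1,1)\setminus\{0\}$ and their norming constants. A lattice shift multiplies the reflection coefficient and the norming constants by $z^{\pm2}$, and time evolution multiplies them by $e^{\pm t(z-1/z)}$ \cite[Chs.~10, 13]{Teschl}. For a traveling wave, these data are therefore supported where $z^2e^{\pm(z-1/z)/V}=1$, with a fixed sign. This equation has finitely many roots on the circle and exactly one in $(-1,1)\setminus\{0\}$. The wave is thus reflectionless with one bound state, and is the soliton. This proves (a).

For (b), the shape of $F/W$ gives $W_1<d$ and $\A'(W_1)<0<\A(W_1)$. Hence $w_S$ lies beyond $w_*$ and $f'(w_S)<V^2$. The force based at $w_S$ is $\hat F(W)=F(W_1)-F(W_1-W)$, and $\hat\A(W_1)=-\A(W_1)<0$. So $\hat\A$ has a positive zero, and
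\[
\hat V_{SK}^2\ge\hat\R(W_1)>\hat F(W_1)/W_1=V^2 .
\]
Part (a) now applies to $\hat F$. Part (c) follows from local continuation and Lemma~\ref{lem:comp}, since $w_S\to w_-$ as $V\downarrow V_{SK}$.
\end{proof}

\section{Floquet multipliers}
\label{sec:floquet}

We return to \eqref{eq:lin} with general coefficients. For $0<\eta<\kappa$, put $\rho_\eta=\exp(4\bar b\sinh\eta-2\eta)<1$.

\begin{proposition}\label{prop:real}
The spectrum of $\M$ in $|\mu|>\rho_\eta$ consists of isolated eigenvalues of finite multiplicity. If $\|K\|\le1$, they are all real and lie in $(\rho_\eta,1]$.
\end{proposition}

We first prove the analogous statement for a system driven by finitely many impulses, and then pass to the limit.

\subsection{Products of kicks}

For $\beta\ge0$, the \emph{kick} $E_j(\beta)$ adds the \emph{increment} $\beta(Dz)_j$ to $z_j$ and leaves the other entries unchanged. A \emph{word} is a finite product of kicks and exactly two factors $T$, acting from right to left. We think of $T$ as moving each entry one place while preserving its identity, and of a word as one period of a repeated process.

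A word $\mathcal W$ is \emph{subcritical} if there is a real sequence $Y$ with $\mathcal WY=Y-1$ such that all increments produced from $Y$ are nonnegative. Here $1$ is the constant sequence, which every factor fixes.

Cyclic rotation of a subcritical word preserves subcriticality and all increments. So at every intermediate state $Y$, one further period produces $Y-1$. During that period the entry at $j-1$ moves to $j+1$. Therefore
\begin{equation}\label{eq:star}
\begin{split}
(DY)_j&=1+(\text{increments received in the next period by the entry now at }j-1)\\
&=1+(\text{increments received in the last period by the entry now at }j+1).
\end{split}
\end{equation}
In particular, $DY\ge1$ at every stage. The increments $k_a$, one for each kick $a$, solve
\begin{equation}\label{eq:inc}
k_a=\beta_a\bigl(1+(Ak)_a\bigr),\qquad k\ge0,
\end{equation}
where the zero-one matrix $A$ is read off from \eqref{eq:star}.

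Conversely, a solution of \eqref{eq:inc} makes the word subcritical. Define the initial $Y$ by \eqref{eq:star}, and run through the word adding the prescribed increments. One period produces $Y-1$, so \eqref{eq:star} holds at every stage. By \eqref{eq:inc}, the prescribed increments are the actual ones.

The relations $TE_j=E_{j+1}T$ and $E_iE_j=E_jE_i$ for $|i-j|\ge2$ leave the increments unchanged. We need one more relation.

\begin{lemma}\label{lem:braid}
Suppose that a subcritical word contains $E_{i+1}(c)E_i(b)E_{i+1}(a)$ with $a>0$. Then $\sigma=a+c-abc>0$, and
\begin{equation}\label{eq:braid}
E_{i+1}(c)E_i(b)E_{i+1}(a)=E_i(ab/\sigma)\,E_{i+1}(\sigma)\,E_i(bc/\sigma).
\end{equation}
This substitution preserves subcriticality and the sum of the increments.
\end{lemma}

\begin{proof}
Let $p=(DY)_{i+1}$ and $r=(DY)_i$ before the three kicks. After the first two kicks, $(DY)_{i+1}=p-b(r+ap)$. All three numbers are at least one. Hence $ab<1$ and $\sigma>0$.

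On any sequence, both sides of \eqref{eq:braid} add $b(r+ap)$ to entry $i$ and $\sigma p-bcr$ to entry $i+1$. This proves the identity and the invariance of the sum. On the right side, the first increment is $bcr/\sigma\ge0$. The second is the total $k\ge0$ previously received by entry $i+1$. The third is $(ab/\sigma)(r+k)\ge0$.
\end{proof}

\begin{lemma}\label{lem:word}
If a subcritical word has an eigenvalue $\mu$ on $X_\eta$ with $|\mu|>e^{-2\eta}$, then $0<\mu<1$.
\end{lemma}

\begin{proof}
For $\alpha\in[0,\infty)^N$, let $P(\alpha)=E_N(\alpha_N)\cdots E_1(\alpha_1)T$. After a translation of indices, the given word has the form
\begin{equation}\label{eq:form}
P(\alpha')P(\alpha)\,\mathcal U,\qquad \mathcal U\text{ a product of kicks at positions }1,\dots,N-1,
\end{equation}
with $\alpha=\alpha'=0$. We will allow general $\alpha,\alpha'$.

On sequences vanishing for $j\le0$, each of $P(\alpha)$, $P(\alpha')$ and the kicks in $\mathcal U$ induces a linear map of $(z_1,\dots,z_N)$. For $x=P(\alpha)z$ this map is
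\[
x_i=z_{i-1}+\alpha_i(z_i-x_{i-1}),\qquad x_0=z_0=0 .
\]
It is triangular with diagonal $\alpha$.

An eigenvector of the given word satisfies $z_{j-2}=\mu z_j$ for $j\le0$. Since it belongs to $X_\eta$ and $|\mu|>e^{-2\eta}$, it vanishes there. It cannot also vanish at $1,\dots,N$, because then $\mu z=T^2z$ and $z=0$. So $\mu$ is an eigenvalue of the induced $N\times N$ matrix.

In any subcritical word \eqref{eq:form}, let $k_i,k_i'$ be the increments of the kicks $\alpha_i,\alpha_i'$. The two lines of \eqref{eq:star} give $k_i\ge\alpha_i(1+k_i')$ and $k_i'\ge\alpha_i'(1+k_i)$. Hence
\begin{equation}\label{eq:nu}
0\le\nu_i:=\alpha_i\alpha_i'<1 .
\end{equation}
It therefore suffices to find such a word with $\mathcal U$ empty and the same characteristic polynomial.

Consider all subcritical words \eqref{eq:form} that have the same characteristic polynomial and sum of increments as the given word, and no more kicks in $\mathcal U$. Since $\beta_a\le k_a$, their parameters and increments form a finite union of compact sets. Choose a word that maximizes $(\nu_N,\dots,\nu_1)$ lexicographically. Among the maximizers, choose one with the fewest kicks in $\mathcal U$.

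Suppose that $\mathcal U$ is not empty, and let $E_i(\beta)$, $\beta>0$, be its leftmost kick. Commuting it through $T$ and applying Lemma~\ref{lem:braid} gives $P(\alpha)E_i(\beta)=E_i(\hat\beta)P(\hat\alpha)$, where
\[
\hat\alpha_{i+1}=\sigma=\alpha_{i+1}+\beta(1-\alpha_i\alpha_{i+1}),\qquad
\hat\alpha_i=\alpha_i\alpha_{i+1}/\sigma,\qquad \hat\beta=\beta\alpha_i/\sigma ,
\]
and the other entries of $\alpha$ are unchanged. If $\alpha_i=0$, the kick disappears and no $\nu_l$ decreases. This contradicts the choice of the word.

If $\alpha_i>0$, pass $E_i(\hat\beta)$ through $P(\alpha')$ in the same way, and rotate the resulting kick to the right end of $\mathcal U$. The new word belongs to the same class. The $\nu_l$ with $l>i+1$ are unchanged, whereas
\begin{align*}
\hat\nu_{i+1}&=\sigma\bigl[\alpha'_{i+1}+\hat\beta(1-\alpha_i'\alpha_{i+1}')\bigr]\\
&=\nu_{i+1}+\beta\bigl[\alpha'_{i+1}(1-\nu_i)+\alpha_i(1-\nu_{i+1})\bigr]>\nu_{i+1}
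\end{align*}
by \eqref{eq:nu}. This is again a contradiction. Thus $\mathcal U$ is empty, and the eigenvalues of the matrix are the $\nu_i$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:real}}

\noindent{\bf Reduction to a determinant.} Let $\M_\chi$ be the monodromy operator for the coefficients $\chi b_0,\chi b_1$, where $0\le\chi(s)\le1$. Let $\Pi$ be the projection onto $|j|\le R$. We use the equivalent norm $\|\hat z\|_{\ell^2}$, where $\hat z_j=e^{-\eta j}z_j/\sqrt{b_j^\infty}$ and $b_j^\infty$ is the limit of $b_j$ at $+\infty$ for $j\ge0$ and at $-\infty$ for $j<0$.

The equation for $\hat z$ has a uniformly bounded tridiagonal generator with zero diagonal. The entries of its symmetric part are at most $\bar b\sinh\eta+O(\operatorname{Lip}\chi)+o(1)$ in modulus as $|j|\to\infty$. If $\Pi z(0)=0$, the Picard series shows that the solution on any fixed finite set of sites tends to zero as $R\to\infty$. This holds uniformly in $\chi$, in $0\le\tau\le2$ and in data of unit norm. Finally, away from $j=0,1$, the map $T^2$ shifts $\hat z$ and multiplies it by $e^{-2\eta}$. For any $\rho_\eta<\rho'<\rho$, the energy estimate therefore gives
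\begin{equation}\label{eq:far}
\|\M_\chi(1-\Pi)\|\le\rho'
\end{equation}
when $R$ is large and $\operatorname{Lip}\chi$ is small.

It follows that the spectrum of $\M$ in $|\mu|>\rho$ is the zero set of the finite determinant
\[
\Delta(\mu)=\det\Bigl(1-\Pi\bigl(\mu-\M(1-\Pi)\bigr)^{-1}\M\Pi\Bigr).
\]
This function is analytic and tends to one at infinity. The orders of its zeros are the algebraic multiplicities, by the Weinstein-Aronszajn formula. This proves the first assertion.

\medskip
\noindent{\bf Approximation by subcritical words.} Assume $\|K\|\le1$, and take $\chi_l(s)=(1-(1+|s|)/l)_+$. Then $\|\sqrt{\chi_lb_1}B\sqrt{\chi_lb_0}\|<1$. A Neumann series gives nonnegative, continuous, compactly supported functions $k_0,k_1$ with
\[
k_j=\chi_lb_j(1+Bk_{j+1}).
\]

Divide $[0,2]$ into equal steps $h$. At the start $\tau$ of each step, apply the kicks $E_j(h\,\chi_lb_j(j+\tau))$, first for even and then for odd $j$. Finish with $T^2$. As $h\to0$, this word converges in norm to $\M_{\chi_l}$ by the Lie product formula.

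Assign the number $\bar k_a=2hk_j(s)$ to the kick $a$ at $s=j+\tau$. By \eqref{eq:star}, $(A\bar k)_a$ is a Riemann sum for $2Bk_{j+1}(s)$. Thus $\beta_a(1+(A\bar k)_a)\le\bar k_a$ for all $a$ when $h$ is small. Monotone iteration from zero solves \eqref{eq:inc}, so the word is subcritical.

We obtain subcritical words $\mathcal W_l$ that converge strongly to $\M$ and satisfy $\|\mathcal W_l(1-\Pi)\|\le\rho$. Their determinants converge to $\Delta$ locally uniformly in $|\mu|>\rho$, as one sees from the Neumann series of the resolvents. By Lemma~\ref{lem:word}, their zeros lie in $(\rho,1)$. Hurwitz's theorem places the zeros of $\Delta$ in $(\rho,1]$. \qed

\section{Stability of the traveling waves}
\label{sec:stab}

We first establish the following property for $0<\eta<\kappa$, and then show that it implies asymptotic stability.
\begin{enumerate}
\item[(L)] The generalized eigenspace of $\M$ at $1$ corresponds under $D$ to the tangent space of the family of waves. The rest of the spectrum lies in a disk of radius less than one.
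\end{enumerate}
The tangent space is spanned by $Q'$ for a superkink, and by $Q'$ and $\partial_VQ$ for a pulse. In both cases
\[
\omega(z)=-\sum_jz_j(DZ)_j
\]
is a bounded functional on $X_\eta$, by Lemma~\ref{lem:tail}. Summation by parts shows that \eqref{eq:lin} conserves it, so $\omega(\M z)=\omega(z)$.

\subsection{Superkinks}
\label{sec:kinks}

Here $Z_0'/\sqrt{b_0}$ is a positive $L^2$ solution of $u=Ku$. By (P1) and (P2), $\|K\|=1$ and this eigenvalue is simple. Proposition~\ref{prop:real} leaves $\mu=1$ as the only spectral point with $|\mu|\ge1$. By \eqref{eq:inj}, its eigenspace is spanned by $Z$.

Since $Z>0$ and $DZ>0$, we have $\omega(Z)<0$. So $(\M-1)z=Z$ has no solution, and the eigenvalue is algebraically simple. This proves (L).

\subsection{Solitary waves}

For a pulse $\|K\|>1$, so Proposition~\ref{prop:real} does not apply directly. We remove the two neutral modes by using the positivity of $Z$. By Lemma~\ref{lem:tail},
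\begin{equation}\label{eq:Ztail}
Z_j(s)=c_je^{-\kappa|s|}\bigl(1+O(e^{-\delta|s|})\bigr),\qquad c_j>0,\qquad \kappa c_j=2b_j^\infty c_{j+1}\sinh\kappa .
\end{equation}

\noindent{\bf The Moutard transformation.} For a solution $z$ of \eqref{eq:lin} in $X_\eta$, set
\[
\Omega_j=\sum_{i<j}(z_{i+1}Z_i-z_iZ_{i+1}),\qquad \tilde z_j=\Omega_j/Z_j,\qquad
\tilde b_j=b_j\frac{Z_{j-1}Z_{j+1}}{Z_j^2},
\]
where $Z_i$ stands for $Z_i(i+\tau)$. Then $\Omega_j\to\omega(z)$ as $j\to\infty$. The derivative of the sum telescopes, giving $d\Omega_j/d\tau=b_j(z_{j+1}Z_{j-1}-z_{j-1}Z_{j+1})$. Hence
\[
\frac{d\tilde z_j}{d\tau}=\frac{b_j}{Z_j^2}\Bigl[Z_j(z_{j+1}Z_{j-1}-z_{j-1}Z_{j+1})-\Omega_j(DZ)_j\Bigr]=\tilde b_j(D\tilde z)_j .
\]
This is again a system of the form \eqref{eq:lin}. Its coefficients are positive and even, converge exponentially, and have the same $\bar b$ and $\kappa$. Denote its operators by $\tilde\M$ and $\tilde K$. We also record the identities
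\begin{equation}\label{eq:inverse}
\frac{z_{j+1}}{Z_{j+1}}-\frac{z_j}{Z_j}=\frac{\Omega_{j+1}-\Omega_j}{Z_jZ_{j+1}},\qquad
\frac{d}{d\tau}\frac{z_j}{Z_j}=\frac{b_j(D\Omega)_j}{Z_j^2}.
\end{equation}

If $\omega(z)=0$, the sum defining $\Omega_j$ may be taken from either end. Summing from the nearer end and using \eqref{eq:Ztail} gives $|\tilde z_j|\le C\sum_ie^{-\kappa|i-j|}|z_i|$. Thus $\tilde z\in X_\eta$.

Conversely, given $\tilde z\in X_\eta$, solve the first equation in \eqref{eq:inverse} with $\Omega=Z\tilde z$ and $z_0=0$. The same bound holds with $z$ and $\tilde z$ interchanged, and $\omega(z)=0$. Also, $\tilde z=0$ exactly when $z$ is a multiple of $Z$.

The transformation therefore conjugates the action of $\M$ on $\ker\omega/\operatorname{span}Z$ to $\tilde\M$. On $\operatorname{span}Z$ and on $X_\eta/\ker\omega$, the operator $\M$ acts as the identity. So in $|\mu|>\rho_\eta$, \emph{the eigenvalues of $\M$ are those of $\tilde\M$ together with the eigenvalue $1$ counted twice}.

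\medskip
\noindent{\bf Two stationary solutions.} The first stationary solution of the transformed system is $1/Z$. Through \eqref{eq:K} it gives an odd solution $u_o$ of $u=\tilde Ku$ that is positive on $s>0$ and tends to $+\infty$. By Lemma~\ref{lem:tp}, $\|\tilde K^o\|\le1$.

If $\psi\in L^2$ solves $\psi=\tilde K^o\psi$, then $(\pm\psi-\epsilon u_o)_+$ is a subsolution with bounded support. It vanishes by (P3) for every $\epsilon>0$, so $\psi=0$. Lemma~\ref{lem:tp} now gives
\begin{equation}\label{eq:l2}
\tilde\lambda_2<1 .
\end{equation}

The second solution comes from varying the speed. Differentiating $q_j(t)$ with respect to $V$ gives a solution $\zeta$ of \eqref{eq:lin} with $D\zeta=\partial_VQ+(\tau/V)Q'$. It satisfies
\begin{equation}\label{eq:zeta}
\zeta_{j-2}(\tau+2)=\zeta_j(\tau)+V^{-2}Z_j,\qquad \omega(\zeta)=\sum_jZ_j\,\partial_Vq_j=H' .
\end{equation}
The transformation annihilates $Z$, so $\tilde\zeta$ is stationary. Let $u$ be the corresponding solution of $u=\tilde Ku$. We claim that
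\begin{equation}\label{eq:signs}
\lim_{s\to-\infty}e^{-\kappa s}u(s)>0,\qquad \lim_{s\to+\infty}e^{-\kappa s}u(s)=C_+H'\quad\text{with }C_+>0 .
\end{equation}
The second limit follows from $\Omega\to H'$, from \eqref{eq:Ztail} and from the transformed equation.

At $-\infty$ we have $\tilde\zeta=O(e^{\eta s})$. Lemma~\ref{lem:tail}(b) gives $\tilde\zeta_j=(y_j+o(1))e^{\kappa s}$ for some constants $y_0,y_1$. The limiting equation and \eqref{eq:Ztail} force $c_0y_0=c_1y_1=:C$, so that $\Omega=(C+o(1))e^{2\kappa s}$. Put $g_j=\zeta_j/Z_j$. By \eqref{eq:zeta},
\[
V^{-2}=\int_0^2\frac{dg_{j-2}}{d\tau}\,d\tau-\bigl(g_j(0)-g_{j-2}(0)\bigr).
\]
Evaluate the right side by \eqref{eq:inverse} and let $j\to-\infty$. The result is
\[
V^{-2}=\frac{4C}{c_0c_1}(\kappa\cosh\kappa-\sinh\kappa).
\]
Hence $C>0$, which proves \eqref{eq:signs}.

\medskip
\noindent{\bf The case $H'>0$.} Suppose that $\tilde\lambda_1>1$, with eigenfunction $\phi>0$. By Lemma~\ref{lem:tail}(a), $\phi\le Ce^{-\kappa_1|s|}$ for some $\kappa_1>\kappa$. On $\{x<y\}$, the function
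\[
J(x,y)=\phi(x)u(y)-u(x)\phi(y)
\]
satisfies $(\tilde K\wedge\tilde K)J=\tilde\lambda_1J$ pointwise. Its negative part $J_-$ is at most $\phi(x)u_-(y)+|u(x)|\phi(y)$. This is square integrable on $\{x<y\}$, because \eqref{eq:signs} shows that $u_-$ has compact support and $|u(x)|\le Ce^{\kappa x}$.

The kernel of $\tilde K\wedge\tilde K$ is nonnegative, so $\tilde\lambda_1\|J_-\|\le\tilde\lambda_1\tilde\lambda_2\|J_-\|$. By \eqref{eq:l2}, $J_-=0$. Thus $u/\phi$ is nondecreasing. This is impossible, since $u/\phi\to+\infty$ as $s\to-\infty$. Therefore $\|\tilde K\|\le1$.

The solution $u(s)+u(-s)$ tends to $+\infty$ at both ends. The argument used for $u_o$ then shows that $1$ is not an eigenvalue of $\tilde K$. By Proposition~\ref{prop:real} and \eqref{eq:inj}, $\tilde\M$ has spectral radius less than one. By \eqref{eq:zeta}, the double eigenvalue $1$ of $\M$ is accounted for by $Z$ and $\zeta$. This proves (L).

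\medskip
\noindent{\bf The case $H'<0$.} Now $u_+$ is a nonzero $L^2$ subsolution that vanishes near $+\infty$. By (P3), $\tilde\lambda_1>1$.

Consider the coefficients $t\tilde b_j$, $0<t\le1$, for which the operator in \eqref{eq:K} is $t^2\tilde K$. Estimate \eqref{eq:far} with $\chi\equiv t$ is uniform in $t$. It gives determinants $\Delta_t(\mu)$ that are smooth in $t$ and real for real $\mu$. By \eqref{eq:inj} and \eqref{eq:l2}, $\Delta_t(1)$ can vanish only at $t_*=\tilde\lambda_1^{-1/2}$. It is positive for $t<t_*$ by Proposition~\ref{prop:real}.

At $t_*$, integrating the positive eigenfunction gives a positive increasing stationary solution $Y$. As in Section~\ref{sec:kinks}, the multiplier $\mu=1$ is simple. Duhamel's formula gives
\[
\frac{d\mu}{dt}\Big|_{t_*}=\frac{\int_0^2\sum_j\tilde b_j(DY)_j^2\,d\tau}{\sum_jY_j(DY)_j}>0 .
\]
So $\Delta_t(1)$ changes sign at $t_*$, and $\Delta_1(1)<0$. Since $\Delta_1(\infty)=1$, the operator $\tilde\M$ has a real eigenvalue greater than one, and so does $\M$. This proves Theorem~\ref{th:pulse}(b).

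\medskip
\noindent{\bf The superkink limit.} Let $S=F(W)$ and $g=\sqrt{F'(W)}\,W$. Averaging the energy over a period gives $2H=\int(\Phi(W)+\frac12WS)\,ds$.

Write $\partial=V^2\,\partial/\partial(V^2)$. Differentiating \eqref{eq:tw} gives $(K-1)\sqrt{F'(W)}\,\partial W=g$. Pairing the differentiated equation with $S$ gives $\int S\,\partial W=\int W\,\partial S-\int WS$. Together these yield
\begin{equation}\label{eq:Hprime}
VH'=2\langle(K-1)^{-1}g,g\rangle-\tfrac32\int WS ,
\end{equation}
where the inverse is taken on even functions.

Let $V\to V_{SK}$ along either branch. By \eqref{eq:split}, $F'(W)\le\theta V^2$ for a fixed $\theta<1$ outside neighborhoods of $\pm L$ of fixed size. Iterating \eqref{eq:tw} shows that $W$ decays at a uniform exponential rate beyond $\pm L$. Thus $\|g\|^2+\int WS\le CL$.

The operator $K$ of the superkink has the simple isolated top eigenvalue $1$. Let $\phi$ be its normalized positive eigenfunction, evaluated at $L-s$. Split $v\in L^2(0,\infty)$ by a partition $\chi_1^2+\chi_2^2=1$ with transition on $[L/4,L/2]$ and slopes $O(1/L)$. Use $F'(W)\le\theta V^2$ on the inner part and \eqref{eq:split} on the outer part. For a fixed $\delta>0$, this gives
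\[
\langle K^{e,o}v,v\rangle\le(1-2\delta+o(1))\|v\|^2+2\delta\langle v,\phi\rangle^2 .
\]
Hence $\lambda_1$ is the only spectral value of $K^e$ above $1-\delta$. Moreover, the normalized positive eigenfunctions $\phi_e,\phi_o$ of $K^e,K^o$ both differ from $\phi$ by $o(1)$ in $L^2$. In particular, $\langle g,\phi_e\rangle$ stays bounded away from zero.

Iterating the eigenvalue equations across the plateau gives $\phi_e,\phi_o=O(e^{-\gamma L})$ on $[0,2]$ for some $\gamma>0$. The kernel of $K^e-K^o$ is supported in $[0,2]^2$, so
\[
0<(\lambda_1-1)\langle\phi_e,\phi_o\rangle=\langle(K^e-K^o)\phi_e,\phi_o\rangle\le Ce^{-2\gamma L}.
\]
By \eqref{eq:Hprime}, $VH'\ge C^{-1}e^{2\gamma L}-CL>0$ for large $L$. This proves Theorem~\ref{th:pulse}(c).

\subsection{Nonlinear stability}

It remains to deduce asymptotic stability from (L). For pulses this implication is due to Friesecke and Pego \cite{FP}. We give a discrete-time version of their argument that also covers fronts.

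Let $p$ denote the phase of a superkink, or the phase and speed of a pulse, and let $p_0$ correspond to $q^*$. Write $Q(p)$ for the initial state of the wave. The map $p\mapsto Q(p)-Q(p_0)$ is $C^1$ into $\ell^2\cap X_\eta$. By (L), we can fix $N$ so that for every $y\in X_\eta$
\[
D\M^ND^{-1}y=\partial_pQ(p_0)\pi+r,\qquad |\pi|\le C\|y\|_\eta,\qquad \|r\|_\eta\le\tfrac14\|y\|_\eta .
\]

Start from $Q(p)+y$, evolve for time $N/V(p)$, and apply $T^{2N}$. By Gronwall's inequality the result is
\[
Q(p)+D\M^ND^{-1}y+e,\qquad \|e\|_\eta\le C\bigl(|p-p_0|+\|y\|_{\ell^2}\bigr)\|y\|_\eta .
\]
Write this state as $Q(p^+)+y^+$ with $p^+=p+\pi$. If $|p-p_0|$ and both norms of $y$ are small, then
\begin{equation}\label{eq:step}
|p^+-p|\le C\|y\|_\eta,\qquad \|y^+\|_\eta\le\tfrac12\|y\|_\eta .
\end{equation}

To control the unweighted norm, we use the relative energy
\[
\mathcal E=\sum_{j\ \rm even}\bigl[\Phi(Q_j+y_j)-\Phi(Q_j)-F(Q_j)y_j\bigr]+\sum_{j\ \rm odd}\tfrac12y_j^2 .
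\]
It is comparable to $\|y\|_{\ell^2}^2$ because $F'>0$. Since $D$ is skew,
\[
\dot{\mathcal E}=\sum_{j\ \rm even}\dot Q_j\bigl[F(Q_j+y_j)-F(Q_j)-F'(Q_j)y_j\bigr].
\]
During one step this is $O(\|y\|_\eta^2)$, by Lemma~\ref{lem:tail} and $2\eta<\kappa$. Replacing $p$ by $p^+$ changes $\mathcal E$ by $O(|\pi|\,\|y\|_{\ell^2}+|\pi|^2)$. Therefore
\begin{equation}\label{eq:step2}
\sqrt{\mathcal E^+}\le\sqrt{\mathcal E}+C\|y\|_\eta .
\end{equation}

For small $\delta$, the estimates \eqref{eq:step} and \eqref{eq:step2} can be iterated indefinitely. They give
\[
\|y_k\|_\eta\le2^{-k}\delta,\qquad \|y_k\|_{\ell^2}\le C\delta,\qquad |p_k-p_\infty|\le C2^{-k}\delta .
\]
The $k$th step ends at time $kN/V_\infty+t_\infty+O(2^{-k}\delta)$, where $t_\infty=O(\delta)$. Absorb $t_\infty$ into the limiting phase, and apply Gronwall's inequality within each step. This gives the two required estimates and completes the proofs of Theorems~\ref{th:kink} and~\ref{th:pulse}. \qed

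\section{Conclusions}
\label{sec:concl}

The family of fronts and pulses computed in \cite{VT} exists in the lattice for any smooth hardening-softening springs that admit a superkink, and it occupies exactly the ranges of speed predicted by the quasicontinuum model. Its superkinks and its sufficiently broad pulses are asymptotically stable.

The stability results extend beyond this class of springs. A monotone superkink is stable whenever the stiffness is positive. A symmetric single-hump pulse with $H'>0$ has no oscillatory instability on the infinite chain, whatever its amplitude. This agrees with the interpretation in \cite{VT,Xu} of the computed complex multipliers as finite-size effects.

Some questions remain. We have not determined the sign of $H'$ at intermediate speeds, even for the cubic force. There Theorem~\ref{th:pulse} reduces stability to this one number, and it does not cover the case $H'=0$. Uniqueness is proved only among symmetric single-hump pulses. Finally, the perturbations are required to decay exponentially ahead of the wave.

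\end{document}
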